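\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fU}{\mathfrak U}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Kthree}{\mathrm{K3}}

\begin{document}

\title{Deformations of birational models of moduli spaces of polarised
symplectic manifolds}
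\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the moduli space of polarised $\Kthree$ surfaces of large
degree cannot be deformed, even birationally: if one fibre of a smooth
projective family is birational to it, then all fibres are. The same
holds for irreducible symplectic manifolds of every deformation type
with $b_2\ge 8$, in particular for both of O'Grady's examples, and for
all but finitely many stable orthogonal modular varieties in each
dimension $n\ge5$. The canonical models of these varieties are therefore
isolated points of the moduli space of varieties of general type.
\end{abstract}

\section{Introduction}

A component of a moduli space of polarised irreducible symplectic
manifolds is birational to a modular variety $X=\Gamma\backslash\cD$,
where $\cD$ is a domain of type IV and dimension $b_2-3$. In many small
degrees $X$ is unirational. Gritsenko, Hulek and Sankaran used
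quasi-pullbacks of the Borcherds form $\Phi_{12}$ to show that $X$ is of
general type in most degrees, for $\Kthree$ surfaces \cite{GHS1} and for
split polarisations on manifolds of $\Kthree^{[2]}$-type \cite{GHS2} and
on O'Grady's tenfolds \cite{GHS3}. Further cases are treated in
\cite{BBBF}, and Ma \cite{Ma} proved general finiteness theorems in
large dimension.

Varieties of general type have moduli of their own, and we ask whether
$X$ moves among them. For a compact quotient by a torsion-free group the
answer is given by the rigidity theorem of Calabi and Vesentini
\cite{CV}. Hacking \cite{Ha} proved an analogous theorem for the moduli
stack of stable curves. These results concern one distinguished model,
and rigidity of a model says little about its function field. For
example $\PP^4$ is rigid, but some smooth rational fourfolds deform to
irrational ones \cite{HPT}.

The groups that occur for symplectic manifolds have much torsion, and
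the smooth projective models of $X$ are often simply connected
\cite{GHS4}. The uniformisation is then recorded only by the branch
locus and the boundary. There is no formal reason for these to survive
when a model is deformed, and a model may contract or flip parts of
them. Nevertheless we prove that, for $\dim X\ge5$ and large degree, no
deformation of any smooth model changes the function field. The precise
statements are Theorem~\ref{thm-main} and Corollary~\ref{cor-hk}. We know
of no earlier result of this kind for these moduli spaces.

The proof has three parts. In Sections~\ref{sec-group} and
\ref{sec-green} we find a disjoint union $Z\subset X$ of special
subvarieties that contains all rational curves, and away from which the
branch divisor is numerically very small. Because of the first property,
a deformation of any model induces a formal deformation of $X\setminus
Z$. In Section~\ref{sec-van} we use the second property to prove a
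vanishing theorem on a linear section $W$ of $X$. In
Section~\ref{sec-def} we deduce that the deformation is trivial in the
formal neighbourhood of $W\setminus Z$, and that this neighbourhood is
large enough to control the birational type of the fibres.

In place of $\Phi_{12}$ we use Kudla's Green function \cite{Ku} and the
inversion formula for the Kudla--Millson theta series \cite{KM}. This is
an analytic form of the relations between Heegner divisors given by
Borcherds products \cite{Bo}. It needs no embedding into a unimodular
lattice, and it also supplies the general type statement that we need
along the way. Excluding rational curves by bounding their intersection
with the boundary is an idea due to Nadel \cite{Na} and to Hwang and To
\cite{HT}.

We do not compute the bound on the degree, and we obtain nothing about
the low degree cases discussed in \cite{GHS3}. The vanishing theorem
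needs $\dim X\ge5$, so the four-dimensional moduli spaces of generalised
Kummer varieties are not covered.

\section{Moduli spaces and modular varieties}
\label{sec-mod}

Let $L$ be an integral lattice of signature $(2,n)$, with discriminant
group $D(L)=L^\vee/L$. Let $\cD=\cD(L)$ be a component of
$$
\{[\omega]\in\PP(L\otimes\CC)\mid(\omega,\omega)=0,\
(\omega,\bar\omega)>0\},
$$
and let $\Orth^+(L)$ be its stabiliser in $\Orth(L)$.

\begin{definition}
Let $c$ be a positive integer. A subgroup $\Gamma<\Orth^+(L)$ of finite
index is \emph{$c$-stable} if each of its elements acts as $+1$ or as
$-1$ on $cD(L)$.
\end{definition}

The stable orthogonal group and its subgroups of finite index are
$1$-stable.

\begin{definition}
A variety $X$ is \emph{birationally isolated} if the following holds.
Let $\cY\to S$ be a flat projective morphism to a connected variety,
whose fibres are irreducible varieties with canonical singularities. If
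one fibre is birational to $X$, then every fibre is birational to $X$.
\end{definition}

\begin{theorem}\label{thm-main}
For $n\ge5$ and $c\ge1$ there is a constant $\Delta(n,c)$ with the
following property. If $L$ has signature $(2,n)$, if $|\det
L|>\Delta(n,c)$ and if $\Gamma$ is $c$-stable, then
$X=\Gamma\backslash\cD(L)$ is of general type and birationally isolated.
\end{theorem}

Canonical singularities persist under small deformations \cite{Ka}, so
the canonical model of $X$ is an isolated point of the moduli space of
stable varieties. There are finitely many lattices of given rank and
determinant. Hence in each dimension $n\ge5$ only finitely many stable
orthogonal modular varieties fail to be birationally isolated.

Some exceptions do occur. The moduli space of Enriques surfaces is
rational \cite{Kon}, and by \cite{HPT} no rational variety of dimension
at least $4$ is birationally isolated.

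\begin{corollary}\label{cor-hk}
Fix a deformation type of irreducible symplectic manifolds with
$b_2\ge8$. If the Beauville degree $h^2$ is sufficiently large, then
every component of the moduli space of such manifolds with a primitive
polarisation $h$ is birationally isolated.
\end{corollary}

\begin{proof}
Let $\Lambda$ be the Beauville lattice, $c$ the exponent of $D(\Lambda)$,
and $L=h^\perp$. By the Torelli theorem (\cite{Ve}, \cite[\S8]{Mar}) a
component is an open subset of $\Gamma\backslash\cD(L)$, where $\Gamma$
has finite index in the stabiliser $\Orth^+(\Lambda,h)$. The projection
$\Lambda^\vee\to L^\vee$ is surjective, so the projection of $\Lambda$
contains $cL^\vee$. For $u\in\Lambda$ and $\gamma\in\Gamma$ we have
$\gamma u-u\in L$. Thus $\Gamma$ is $c$-stable. Finally $|\det
L|=h^2|\det\Lambda|/\operatorname{div}(h)^2\ge h^2/c$.
\end{proof}

This covers $\Kthree$ surfaces, the $\Kthree^{[m]}$-types and O'Grady's
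manifolds of dimensions $6$ and $10$, with split or non-split
polarisation. It also covers any further deformation type with
$b_2\ge8$.

From now on $n\ge5$ and $c$ are fixed and $\Gamma$ is $c$-stable. The
letter $\kappa$ denotes various positive constants depending only on $n$
and $c$. We write $X^*$ for the Baily--Borel compactification, whose
boundary has dimension at most $1$. The tautological line bundle
$\lambda$ on $\cD$ gives an ample $\QQ$-line bundle on $X^*$. We fix $e$
such that $\lambda^e$ is very ample, and we often write line bundles
additively. On $\cD$ we have
\begin{equation}\label{eq-T}
T_\cD\cong\Omega_\cD\otimes\lambda^{-2},\qquad K_\cD\cong\lambda^n .
\end{equation}
With $dd^c=\frac{i}{2\pi}\partial\bar\partial$, the curvature of
$\lambda$ is the K\"ahler form $\eta=-dd^c\log(\omega,\bar\omega)$.

For $r\in L\otimes\RR$ and $x=[\omega]\in\cD$ put
$$
h_r(x)=\frac{2|(r,\omega)|^2}{(\omega,\bar\omega)},\qquad
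\|r\|_x^2=2h_r(x)-(r,r).
$$
Thus $h_r(x)$ is the square of the projection of $r$ to the positive
plane defined by $x$, and $\|\cdot\|_x$ is a Euclidean norm. The zero set
of $h_r$ is denoted by $H_r$.

\section{The modular group and sublattices of small determinant}
\label{sec-group}

In this section we define the locus $Z$ and describe the branching of
$\cD\to X$ away from it. For a non-degenerate lattice $T$ we write
$|T|=|\det T|^{1/2}$. A primitive sublattice $T\subset L$ of signature
$(2,\rk T-2)$ is called \emph{admissible}. It defines a subdomain
$\cD(T)\subset\cD$. Suppose that we are given constants
$$
A_2,\dots,A_{n+2}\quad\text{with}\quad A_2\ge1,\quad A_{j+1}\ge A_j^2 .
$$
They will be chosen in Section~\ref{sec-green}. An admissible $T$ is
\emph{small} if $|T|\le A_{\rk T}$. We shall take
$\Delta(n,c)=A_{n+2}^2$, so we assume that $L$ is not small.

\begin{lemma}\label{lem-small}
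Let $T$ be a maximal small sublattice, of rank $j$, and let
$x\in\cD(T)$.
\begin{itemize}
\item[\rm(i)] If $r\in L\setminus T$, then $\|r\|_x>A_{j+1}/A_j$.
\item[\rm(ii)] If $T'\not\subset T$ is admissible and $x\in\cD(T')$,
then $|T'|>A_{j+1}/A_j$.
\item[\rm(iii)] No other maximal small sublattice $T'$ has
$x\in\cD(T')$.
\end{itemize}
\end{lemma}

\begin{proof}
If $x\in\cD(T')$, then $|T'|$ is the covolume of $T'$ for $\|\cdot\|_x$,
and $|T'|\ge1$. The primitive closure of $T+\ZZ r$ is admissible and not
small, and its covolume is at most $|T|\,\|r\|_x$. This gives (i).

If $x\in\cD(T')$, then $T\cap T'$ and the primitive closure $T''$ of
$T+T'$ are admissible. By submodularity of covolumes,
$$
|T''|\le|T''|\,|T\cap T'|\le|T|\,|T'|.
$$
This gives (ii). For (iii) we may assume that $\rk T'\le j$. Then
$|T'|\le A_j\le A_{j+1}/A_j$, contradicting (ii).
\end{proof}

There are finitely many $\Gamma$-orbits of small sublattices. The images
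of their domains form a closed algebraic subset $Z\subsetneq X$, and we
put $X^\circ=X\setminus Z$.

Fix an even number $m_0=m_0(n)$ such that $\gamma^{m_0}$ is unipotent
for every quasi-unipotent $\gamma\in\mathrm{GL}_{n+2}(\ZZ)$. We shall
always take $A_2\ge(cm_0)^{(n+2)/2}$.

\begin{lemma}\label{lem-fix}
There is a constant $R=R(n,c)\ge1$ with the following property. Suppose
that $\gamma\in\Gamma\setminus\{\pm1\}$ fixes a point $x\in\cD$ lying
over $X^\circ$. Then near $x$ the fixed locus of $\gamma$ is an
intersection of divisors $H_r$ with $r\in L$ and $0<-(r,r)\le R$.
\end{lemma}

\begin{proof}
After changing the sign of $\gamma$ we have $c(\gamma-1)L^\vee\subset
L$. Let $L_\gamma$ be the orthogonal complement of the invariant
sublattice. The projection $L^\vee\to L_\gamma^\vee$ is surjective, so
$c(\gamma-1)L_\gamma^\vee\subset L_\gamma$. As $\gamma$ has finite order,
$\sum_{i=0}^{m_0-1}(1-\gamma^i)$ acts on $L_\gamma^\vee$ as $m_0$. Hence
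$cm_0L_\gamma^\vee\subset L_\gamma$ and
$|L_\gamma|\le(cm_0)^{(n+2)/2}$.

Write $x=[\omega]$. If $\gamma\omega\ne\omega$, then $L_\gamma$ is small
and $x\in\cD(L_\gamma)$, which is excluded. So $L_\gamma$ is negative
definite, and the fixed locus near $x$ is its orthogonal complement. By
Minkowski's theorem a definite integral lattice of bounded determinant
is spanned over $\QQ$ by vectors of bounded length.
\end{proof}

Let $\Gamma'<\Gamma$ be the principal congruence subgroup of a prime
level $\ell>2\sqrt R$. It is neat. Put $X'=\Gamma'\backslash\cD$, let
$\pi\colon X'\to X$ be the projection, and let $Z'=\pi^{-1}(Z)$ with its
reduced structure. By Lemma~\ref{lem-small}(iii), $Z'$ is smooth. The
stabiliser of $T$ in $\Gamma'$ acts trivially on the definite lattice
$T^\perp$. So the normal bundle of each component of $Z'$ is a sum of
copies of $\lambda^{-1}$.

Let $B\subset X'$ be the reduced image of the $H_r$ with $r\in L$ and
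$0<-(r,r)\le R$. Through any point of $\cD$ there pass at most
$(2\sqrt R+1)^n$ of these $H_r$. If $\gamma\in\Gamma'$ and $H_r$ meets
$H_{\gamma r}$, then $r-\gamma r\in\ell L$ lies in a definite subspace
and has square at least $-4R$, so it is zero. Thus each component $H$ of
$B$ is smooth, with normal bundle $\lambda^{-1}$. We write $B_H=B-H$.

If $H$ is the mirror of a reflection in $\pm\Gamma$, this reflection
splits $\Omega_{X'}|_H$ as $\Omega_H\oplus\lambda$. We then define
$\Omega^H$ to be the kernel of $\Omega_{X'}\to\lambda|_H$. It is locally
free, and $\Omega^H|_H$ is an extension of $\Omega_H$ by $\lambda^2$. For
the other components we put $\Omega^H=\Omega_{X'}$. The bundles
$\Omega_{X'}$ and $\Omega_H$ have semipositive curvature in the sense of
Griffiths. Hence $\Omega_{X'}$ and $\Omega^H|_H$ are nef on complete
subvarieties.

\begin{lemma}\label{lem-I}
Let $\cI$ be the image of $\pi^*\Omega_X\to\Omega_{X'}$. There is a
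positive integer $a=a(n)$ such that on $X'\setminus Z'$
$$
\Omega_{X'}(-aB)\subset\cI\qquad\text{and}\qquad
\Omega^H(-aB_H)\subset\cI\subset\Omega^H
$$
for every component $H$ of $B$.
\end{lemma}

\begin{proof}
Locally $\pi$ is the quotient map of a linear action of a finite group,
whose order is bounded in terms of $n$. There are finitely many such
actions up to isomorphism, each with finitely many mirrors. The sheaf
$\Omega_{X'}/\cI$ is supported on the fixed loci of the non-trivial
elements. We have $\cI\subset\Omega^H$, and the quotient is supported on
the fixed loci other than $H$. Each of these sheaves is killed by a
bounded power of the ideal of its support. By Lemma~\ref{lem-fix} the
supports lie in $B$ and in $B_H$ respectively.
\end{proof}

\section{Green functions and rational curves}
\label{sec-green}

Let $Y$ be a smooth projective variety and $f\colon Y\to X^*$ a
non-constant morphism whose image meets $X$. We call a prime divisor
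$P\subset Y$ \emph{ramified} if $f$ has no holomorphic lift to $\cD$ near
a general point of $P$. This includes the divisors mapping to the
boundary.

\begin{theorem}\label{thm-thin}
{\rm(i)} There is a positive integer $b=b(n,c)$ such that $B\cdot C\le
b\,\lambda\cdot C$ for every complete curve $C\subset X'$.

For any $\varepsilon>0$ the $A_j$ can be chosen, depending only on $n$,
$c$ and $\varepsilon$, so that the following statements also hold.

{\rm(ii)} Let $C\subset X'$ be an irreducible complete curve not
contained in $Z'$. Then the preimage of $Z'$ in the normalisation of $C$
has length at most $\varepsilon\lambda\cdot C$. Moreover $\sum H\cdot
C\le\varepsilon\lambda\cdot C$, where $H$ runs over the components of $B$
that do not contain $C$.

{\rm(iii)} If $f(Y)$ meets $X^\circ$, then $\varepsilon
f^*\lambda-\sum_{P\ \mathrm{ramified}}P$ is pseudo-effective.
\end{theorem}

The proof uses Lemmas~\ref{lem-green}--\ref{lem-lelong} below. Over a
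dense Zariski open set $Y^\circ$ the map $f$ lifts to $X'$ after a finite
\'etale cover. It therefore lifts to a map $F$ from the universal cover
of $Y^\circ$ to $\cD$. Let $N\subset L$ be the negative definite lattice
of vectors orthogonal to the whole image of $F$, and let
$N^*=(N\otimes\QQ)\cap L^\vee$. A deck transformation changes $F$ by an
element of $\Gamma$, which preserves $N$.

For $0<y\le1$, $r\in L$ and $v\in L^\vee$ put
$$
w(r)=e^{\pi y(r,r)},\qquad
w^\vee(v)=|L|^{-1}y^{-(n+2)/2}e^{\pi(v,v)/y},
$$
$$
\alpha=\sum_{r\in N}w(r)\ge1,\qquad\alpha^\vee=\sum_{v\in N^*}w^\vee(v).
$$
Let $\beta(s)=\int_1^\infty e^{-su}\,du/u$. Then $\beta(s)=-\log s+O(1)$
near $0$, and
\begin{equation}\label{eq-beta}
\tfrac12e^{-2s}\le\beta(s)\le e^{-s}\log(1+1/s).
\end{equation}
We define a function $Y^\circ\to[0,\infty]$ by
$$
\Psi_y=\frac1{\alpha+\alpha^\vee}\Big(\sum_{r\in L\setminus
N}w(r)\beta(2\pi yh_r)+\sum_{v\in L^\vee\setminus
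N^*}w^\vee(v)\beta(2\pi h_v/y)\Big)\circ F.
$$

\begin{lemma}\label{lem-green}
The function $\Psi_y$ is locally integrable, and $f^*\eta-dd^c\Psi_y$
extends to a closed positive current on $Y$ in the class $f^*\lambda$.
\end{lemma}

\begin{proof}
We first check convergence. Let $V_0\subset L\otimes\RR$ be the subspace
orthogonal to the image of $F$. The monodromy representation on
$L\otimes\RR$ of the finite cover of $Y^\circ$ is semisimple, and its
isotypic components are subvariations of Hodge structure \cite{De}. They
are defined over the real algebraic numbers. One of them, $V_1$, contains
all the positive planes. If $V_0\cap V_1\ne0$, then the monodromy
preserves a definite form on $V_1$, as it does on $V_1^\perp$. It is then
finite and $f$ is constant, which we have excluded. So $V_0=V_1^\perp$.

By Liouville's inequality, the distance from $v\in L^\vee\setminus N^*$
to $V_0$ is at least a constant times a fixed negative power of $\|v\|$.
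The holomorphic functions $(v,\omega)\circ F$ lie in a finite-dimensional
space. So the integral of $|\log h_v\circ F|$ over a compact set grows at
most logarithmically in $\|v\|$. Since $e^{\pi y(r,r)-2\pi
yh_r}=e^{-\pi y\|r\|^2}$, both series converge in $L^1_{\rm loc}$ by
\eqref{eq-beta}.

Near $[\omega_0]$, with $(\omega_0,\bar\omega_0)=2$, use the coordinates
$\omega=\omega_0+z-\frac14(z,z)\bar\omega_0$, where $z$ is orthogonal to
$\omega_0$ and $\bar\omega_0$ and is written in an orthonormal basis. From
$dd^c\log h_r=[H_r]+\eta$ we obtain Kudla's formula
$$
dd^c\big(e^{\pi y(r,r)}\beta(2\pi yh_r)\big)=\varphi_y(r)-e^{\pi
y(r,r)}[H_r],
$$
where at $z=0$
$$
\varphi_y(r)=e^{-\pi y\|r\|^2}\,\frac{i}{4\pi}\Big(4\pi
y\,(r,dz)\wedge(r,d\bar z)-\sum_kdz_k\wedge d\bar z_k\Big).
$$
The Fourier transform of $(4\pi t^2-1)e^{-\pi t^2}$ is its negative.
Evaluating on a tangent vector and applying Poisson summation therefore
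gives
$$
\sum_{r\in L}\varphi_y(r)+|L|^{-1}y^{-(n+2)/2}\sum_{v\in
L^\vee}\varphi_{1/y}(v)=0.
$$
For $r\in N\otimes\QQ$ we have $F^*\varphi_y(r)=-e^{\pi
y(r,r)}F^*\eta$. The remaining terms thus add up to
$(\alpha+\alpha^\vee)F^*\eta$, and so $dd^c\Psi_y\le f^*\eta$.

If $s$ is a local generator of $\lambda^e$ on $X^*$, its Petersson norm is
locally bounded below. So the plurisubharmonic potential
$-\frac1e\log\|s\circ f\|^2-\Psi_y$ is locally bounded above on $Y$, and
it extends across $Y\setminus Y^\circ$.
\end{proof}

Let $\nu_P(y)$ be the generic Lelong number of this current along $P$. By
Siu's decomposition \cite[Ch.~III]{Dem},
\begin{equation}\label{eq-siu}
f^*\lambda-\sum\nu_P(y)P\quad\text{is pseudo-effective}
\end{equation}
for any finite set of prime divisors $P$. To prove that $\nu_P(y)\ge\nu$
it is enough to show that $\liminf_{q\to0}\Psi_y/\log|q|^{-2}\ge\nu$ on
discs, with coordinate $q$, transversal to $P$ at a general point.

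We use two facts about a Euclidean lattice $M$ of rank at most $n+2$:
\begin{equation}\label{eq-theta}
\frac1{\operatorname{covol}M}\le\sum_{v\in
M}e^{-\pi\|v\|^2}\le\kappa\max_{M'}\frac1{\operatorname{covol}M'}.
\end{equation}
Here $M'$ runs over the primitive sublattices, including $0$. The first
inequality is Poisson summation, and the second follows by taking a
reduced basis. We also note that if $M\subset L^\vee$ is primitive and
negative definite, then $T=M^\perp\cap L$ is admissible and
\begin{equation}\label{eq-dual}
|T|=|L|\,|M|.
\end{equation}
Let $\mu\ge1$ be the minimum of $|T'|$ over the admissible $T'$ with
$\cD(T')$ containing the image of $F$.

\begin{lemma}\label{lem-alpha}
We have $\alpha^\vee\le\kappa y^{-(n+2)/2}/\mu$. If $f(Y)$ meets
$X^\circ$, then $\mu>A_2$. If in addition the closure of the image of $F$
meets $\cD(T)$, where $T$ is maximal small of rank $j$, then with
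$Q=A_{j+1}/A_j$
$$
\mu>Q,\qquad\alpha\le\kappa y^{1-j/2}+\kappa y^{-n/2}e^{-\pi yQ^2/2}.
$$
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq-theta} for $N^*$ and from
\eqref{eq-dual}, since $y\le1$. If $f(Y)$ meets $X^\circ$, then none of
the $T'$ in the definition of $\mu$ is contained in a small sublattice.
So $\mu>A_2$, and in the last case $\mu>Q$ by Lemma~\ref{lem-small}(ii).
The lattice $N\cap T$ is integral of rank at most $j-2$. By
\eqref{eq-theta} it contributes at most $\kappa y^{1-j/2}$ to $\alpha$.
The other vectors of $N$ have length greater than $Q$, by
Lemma~\ref{lem-small}(i), and they give the second term.
\end{proof}

Now consider a disc transversal to $P$ at a general point. Write
$q=e^{2\pi i\tau}$. Then $F$ gives a map from the upper half plane to
$\cD$, with $F(\tau+1)=\gamma F(\tau)$ for some $\gamma\in\Gamma$. If
$f(P)$ meets $X$, then $F(\tau)$ converges to a fixed point $x\in\cD$ of
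$\gamma$, and $F$ is a holomorphic function of $q^{1/m_0}$. Orders of
vanishing, measured in $q$, then lie in $\frac1{m_0}\ZZ$.

\begin{lemma}\label{lem-lelong}
{\rm(a)} If $r\in L\setminus N$ satisfies $0<-(r,r)\le R$, and
$(r,\omega)$ vanishes to order $o$ at $q=0$, then
$$
\nu_P(y)\ge o\,\frac{(yR)^{-1/2}-1}{1+\alpha^\vee}.
$$
{\rm(b)} If $T$ is small of rank $j$, and the ideal of $\cD(T)$ vanishes
to finite order $o$ at $q=0$, then
$$
\nu_P(y)\ge o\,\frac{y^{-j/2}A_j^{-1}-\alpha^\vee}{\alpha+\alpha^\vee}.
$$
{\rm(c)} If $f(P)$ lies in the boundary, then
$\nu_P(y)\ge\big(\kappa y(1+\alpha^\vee)\big)^{-1}$.
\end{lemma}

\begin{proof}
All terms of $\Psi_y$ are non-negative, so we may discard any of them.

(a) Keep the vectors $kr+u$ with $k\ne0$ and $u\in N$. They all give the
order $o$. Since $w(kr+u)+w(kr-u)\ge2w(kr)w(u)$, their total weight is at
least $\alpha\sum_{k\ne0}e^{-\pi yk^2R}\ge\alpha((yR)^{-1/2}-1)$.

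(b) Keep the vectors of $M=T^\perp\cap L^\vee$ that are not in $N^*$. By
\eqref{eq-theta} and \eqref{eq-dual} we have $\sum_{v\in M}w^\vee(v)\ge
y^{-j/2}/|T|$. The vectors in $N^*$ account for at most $\alpha^\vee$.

(c) Put $t=\operatorname{Im}\tau$. By the Schwarz lemma $\gamma$ moves
$F(\tau)$ by at most $\kappa/t$. So $\gamma$ is quasi-unipotent and
$g=\gamma^{m_0}$ is unipotent. We have $g\ne1$, since otherwise $F$ would
extend over the puncture. The singular values of $g$ for
$\|\cdot\|_{F(\tau)}$ are $1+O(1/t)$ and have product $1$. For the
Hilbert--Schmidt norm, a triangular form of $g$ now shows that
$$
\|g-1\|^2=\|g\|^2-(n+2)\le\kappa/t^2
$$
when $t\ge1$.

As $m_0$ is even, $c(g-g^{-1})$ maps $L^\vee$ to $L$. It is non-zero and
skew-adjoint, and it kills $N$. So it is a non-zero element of
$\bigwedge^2(N^\perp\cap L)$ of norm at most $\kappa/t$. The first two
vectors of a reduced basis of $N^\perp\cap L$ therefore span a lattice
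$M$ of covolume at most $\kappa/t$. Keep the vectors $r+u$ with $r\in
M\setminus0$ and $u\in N$. Using \eqref{eq-beta}, $h_r\le\|r\|^2$ and
\eqref{eq-theta}, we get
$$
(\alpha+\alpha^\vee)\Psi_y\ge\frac\alpha2\sum_{r\in M\setminus0}e^{-3\pi
y\|r\|^2}\ge\frac\alpha2\Big(\frac t{\kappa y}-1\Big).
$$
Since $4\pi t=\log|q|^{-2}$, this proves (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-thin}]
For (i) and (ii) let $Y$ be the normalisation of $C$. Then
\eqref{eq-siu} says that $\sum\nu_P(y)\le\lambda\cdot C$. The components
of $B$ that contain $C$ have negative degree on it. The others correspond
to vectors $r\notin N$, and at most $(2\sqrt R+1)^n$ of them pass through
a point. So (i) follows from Lemma~\ref{lem-lelong}(a) with $y=1/(4R)$
and from the first bound of Lemma~\ref{lem-alpha}.

Put $K=(n+1)m_0(2\sqrt R+1)^n/\varepsilon$. Choose $y_1$ so small that,
when $\alpha^\vee\le1$, the bounds (a) and (c) are at least $Ko$ and $K$.
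Choose $A_2$ so large that $\alpha^\vee\le1$ for $y=y_1$ and $\mu>A_2$.
Given $A_j$, with $2\le j\le n+1$, choose $y_j$ so small that
$$
y_j^{-j/2}A_j^{-1}-1\ge K\big(\kappa y_j^{1-j/2}+2\big),
$$
with $\kappa$ as in Lemma~\ref{lem-alpha}. Then choose $A_{j+1}\ge A_j^2$
so large that the last case of that lemma gives $\alpha^\vee\le1$ and
$\alpha\le\kappa y_j^{1-j/2}+1$ for $y=y_j$.

Suppose that $f(Y)$ meets $X^\circ$, and put
$\nu_P=\sum_{j=1}^{n+1}\nu_P(y_j)$. Then $(n+1)f^*\lambda-\sum\nu_PP$ is
pseudo-effective. We have $\nu_P\ge Ko$ in case (a), and in case (b) when
$T$ is maximal. In case (c) we have $\nu_P\ge K$. This proves (ii).

For (iii) it remains to treat a ramified $P$ for which $f(P)$ meets $X$.
If the limit point $x$ lies over $Z$, we are in case (b). Otherwise we
apply Lemma~\ref{lem-fix} to $\gamma$. As $P$ is ramified, $\gamma$ does
not fix the image of $F$ pointwise. So one of the vectors $r$ defining
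its fixed locus is not in $N$, and we are in case (a). In both cases
$o\ge1/m_0$, and hence $\nu_P\ge(n+1)/\varepsilon$.
\end{proof}

\begin{corollary}\label{cor-rat}
If $\varepsilon$ is sufficiently small in terms of $n$, then $X$ is of
general type and no rational curve in $X^*$ meets $X^\circ$.
\end{corollary}

\begin{proof}
Let $f\colon Y\to X^*$ be a resolution, and let $D$ be the sum of the
ramified divisors. For sufficiently divisible $m$, a modular form of
weight $nm$ defines an $m$-canonical form with at most logarithmic poles
\cite{Mu}. This form is regular along the unramified divisors. Hence
$K_Y+D-nf^*\lambda$ is $\QQ$-effective. By Theorem~\ref{thm-thin}(iii),
$K_Y-(n-\varepsilon)f^*\lambda$ is pseudo-effective, so $K_Y$ is big.

Now let $f\colon\PP^1\to X^*$ be non-constant, with image meeting
$X^\circ$, and let $s$ be the number of ramified points. Then
$s\le\varepsilon\deg f^*\lambda$. Away from these points $f$ lifts locally
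to $\cD$. So $s\ge3$, and the Schwarz lemma gives $\deg f^*\lambda=\int
f^*\eta\le\kappa s$, with $\kappa$ depending only on $n$. This is
impossible if $\kappa\varepsilon<1$.
\end{proof}

\section{A vanishing theorem}
\label{sec-van}

We now fix all the constants. The integers $a$ and $b$ of
Lemma~\ref{lem-I} and Theorem~\ref{thm-thin} do not depend on the $A_j$.
Put
$$
k_0=n+4ab+1,
$$
take $\varepsilon<1/(2a+k_0)$ small enough for Corollary~\ref{cor-rat},
and choose the $A_j$ accordingly.

Let $W$ be the intersection of two general members of $|\lambda^e|$ on
$X^*$. It misses the boundary, and it is a normal projective variety of
dimension $n-2\ge3$. Put $W^\circ=W\setminus Z$ and
$\cO_W(1)=\lambda^e|_W$.

\begin{theorem}\label{thm-van}
For all $i\ge0$ we have
$\Ext^1_{W^\circ}\big(\Omega_X|_{W^\circ},\cO_{W^\circ}(-i)\big)=0$.
\end{theorem}

We first prove a version that allows poles along $B$, and then remove the
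poles. By Bertini's theorem $W'=\pi^{-1}(W)$ is smooth and irreducible. It
is transversal to $Z'$, to the components $H$ of $B$, and to the smooth
varieties $H\cap Z'$. Let $\widehat X\to X'$ be the blow-up of $Z'$, and
let $\widehat W$ be the preimage of $W'$. Let $E\subset\widehat W$ be the
preimage of $Z'$, including any divisorial components of $Z'$. Then $E$ is
a smooth divisor and $\widehat W\setminus E=W'\setminus Z'$. We omit
pullbacks from the notation.

Each component of $E$ is the product of a component of $Z'\cap W'$ with a
projective space, and $\cO(-E)$ restricts to $\lambda\boxtimes\cO(1)$ on
it. By Theorem~\ref{thm-thin}(i), $b\lambda-B$ is nef on $W'$. Hence
\begin{equation}\label{eq-E}
(-kE-lB-l'\lambda)|_E\ \text{ is ample if }\ l\ge0\ \text{ and }\
k>\max(0,\,lb+l').
\end{equation}

\begin{lemma}\label{lem-ample}
The divisor $2\lambda-aB-k_0E$ is ample on $\widehat W$.
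\end{lemma}

\begin{proof}
For small $\delta>0$ the divisor $\lambda-\delta E$ is ample. The divisor
$\lambda-aB-(k_0-\delta)E$ is nef: for curves in $E$ this follows from
\eqref{eq-E}, and for the other curves from Theorem~\ref{thm-thin}(ii).
Their sum is ample.
\end{proof}

\begin{lemma}\label{lem-H1}
For all $l\ge0$ we have $H^1\big(W'\setminus
Z',\,T_{X'}(aB)\otimes\lambda^{-l}\big)=0$.
\end{lemma}

\begin{proof}
Put $\mathcal G_k=T_{X'}(aB+kE)\otimes\lambda^{-l}$ on $\widehat W$. Every
class comes from $H^1(\widehat W,\mathcal G_k)$ for some $k\ge k_0$. By
\eqref{eq-T} and \eqref{eq-E}, $\mathcal G_k|_E$ is dual to
$\Omega_{X'}\otimes\det\Omega_{X'}\otimes\cL$ with $\cL$ ample. The bundle
$\Omega_{X'}$ is nef and $\dim E\ge2$. So Griffiths' vanishing theorem
\cite[7.3.2]{La} and Serre duality give $H^1(E,\mathcal G_k|_E)=0$. We may
therefore take $k=k_0$.

By \eqref{eq-T} and Lemma~\ref{lem-ample}, $\mathcal
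G_{k_0}=\Omega_{X'}\otimes M^{-1}$ with $M$ ample. This bundle maps to
$\Omega_{\widehat X}|_{\widehat W}\otimes M^{-1}$, isomorphically away
from $E$. It is enough to show that the latter bundle has no $H^1$. This
follows from the sequence
$$
0\longrightarrow(\lambda^{-e})^{\oplus2}\longrightarrow\Omega_{\widehat
X}|_{\widehat W}\longrightarrow\Omega_{\widehat W}\longrightarrow0
$$
and the Kodaira--Akizuki--Nakano theorem, since $\dim\widehat W\ge3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-van}]
Using the trace, it is enough to split the pullback of an extension to
$W'\setminus Z'$. Put $\cN=\lambda^{-ei}$, and let $\cI_W$ be the image of
$\pi^*\Omega_X|_{W'}\to\Omega_{X'}|_{W'}$. The kernel of this map is
supported over the singular locus of $X$, hence in codimension at least
$2$. So it has no $\Ext^1$ with values in $\cN$, and our extension comes
from an extension
$$
0\longrightarrow\cN\longrightarrow\cP\longrightarrow\cI_W\longrightarrow0
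$$
on $W'\setminus Z'$. By Lemmas~\ref{lem-I} and \ref{lem-H1}, this splits
over the subsheaf $\Omega_{X'}(-aB)|_{W'}$ of $\cI_W$. The preimage of that
subsheaf contains $\cP(-aB)$. We obtain a map $\rho\colon\cP\to\cN(aB)$
that restricts to the inclusion on $\cN$. We show that $\rho$ has no
poles.

Suppose that $\rho$ has a pole of order $j\ge1$ along $H\cap W'$, where
$H\not\subset Z'$ is a component of $B$. Its leading coefficient kills
$\cN$, so it defines a map from $\cI_W$ to $\cN(jH+aB_H)|_H$. By
Lemma~\ref{lem-I} we get a non-zero map
$$
\sigma\colon\Omega^H\longrightarrow\cL=\lambda^{-j-ei}(2aB_H)
$$
on $(H\cap W')\setminus Z'$.

Let $\widehat H\subset\widehat W$ be the strict transform of $H\cap W'$. It
is smooth, and $E\cap\widehat H$ is empty or a smooth divisor of dimension
$n-4\ge1$. If $\sigma$ has a pole of order $k$ along a component of this
divisor, we get on that component a non-zero map from the nef bundle
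$\Omega^H$ to $\cL(kE)$. On $H$ we have $B_H=B+\lambda$. So \eqref{eq-E}
shows that $\cL(kE)$ is anti-ample there when $k>4ab$. Therefore $k\le
k_0$, and $\sigma$ extends to a map $\Omega^H\to\cL(k_0E)$ on $\widehat
H$.

On a general curve $C\subset\widehat H$, Theorem~\ref{thm-thin}(ii) gives
$$
\deg\cL(k_0E)|_C\le\big(-1+(2a+k_0)\varepsilon\big)\lambda\cdot C<0.
$$
This contradicts the nefness of $\Omega^H$. So $\rho$ takes values in
$\cN$, and the extension splits.
\end{proof}

We shall also need the following consequence of \eqref{eq-E}.

\begin{lemma}\label{lem-fin}
The space $H^0(W'\setminus Z',\lambda^l)$ is finite-dimensional for all
$l$, and it is zero for $l<0$.
\end{lemma}

\begin{proof}
By \eqref{eq-E} a section has a pole of order at most $\max(l,0)$ along
$E$.
\end{proof}

\section{Deformations of birational models}
\label{sec-def}

In this section we complete the proof of Theorem~\ref{thm-main}. We know
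from Corollary~\ref{cor-rat} that $X$ is of general type. Let $\cY\to S$
be a flat projective family with canonical fibres, such that $Y=\cY_0$ is
birational to $X$. Any two points of $S$ are joined by a chain of curves.
So we may assume that $S$ is a smooth affine curve, with local parameter
$t$ at $0$.

The total space $\cY$ has canonical singularities \cite{Ka}, and the
plurigenera of the fibres are constant \cite{Ta}. In particular all
fibres are of general type.

\begin{lemma}\label{lem-g}
There is an open subset $Y_1\subset Y$ on which the birational map
$Y\dashrightarrow X$ is a proper morphism $g\colon Y_1\to X^\circ$.
\end{lemma}

\begin{proof}
Let $\overline Y\subset Y\times X^*$ be the closure of the graph. The
fibres of $\overline Y\to Y$ are rationally chain connected \cite{HM2}. By
Corollary~\ref{cor-rat}, a fibre that meets $Y\times X^\circ$ is a single
point. By Zariski's main theorem, $\overline Y\cap(Y\times X^\circ)$ maps
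isomorphically onto an open subset of $Y$.
\end{proof}

Both $Y_1$ and $X^\circ$ have rational singularities, so
$g_*\cO_{Y_1}=\cO_{X^\circ}$ and $R^1g_*\cO_{Y_1}=0$. The deformation can
therefore be blown down in the usual way. That is,
$$
\cR=\varprojlim_l\ g_*\big((\cO_\cY/t^l)|_{Y_1}\big)
$$
is a sheaf of flat $\CC[[t]]$-algebras on $X^\circ$ with
$\cR/t\cR=\cO_{X^\circ}$.

Let $U\subset X^\circ$ be the set of smooth points over which $g$ is an
isomorphism. Its complement has codimension at least $2$, and we may regard
$U$ as an open subset of $Y$. Choose $W$ as in Section~\ref{sec-van}, and
general enough that $W^\circ\setminus U$ has codimension at least $2$ in
$W^\circ$. Let $\fU$ be the formal completion of $U$ along $W\cap U$.

\begin{lemma}\label{lem-triv}
The completion of $\cO_\cY$ along $W\cap U$ is isomorphic to
$\cO_\fU[[t]]$ as a sheaf of $\CC[[t]]$-algebras, by an isomorphism that is
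the identity modulo $t$.
\end{lemma}

\begin{proof}
Let $\fa\subset\cR$ be the ideal of $W^\circ$. It is locally generated by a
regular sequence, and $\fa/\fa^2$ is an extension of
$\cO_{W^\circ}(-1)^{\oplus2}$ by $\cO_{W^\circ}$. So
$$
\cN_j=t\fa^j/t\fa^{j+1}\cong\operatorname{Sym}^j(\fa/\fa^2)
$$
is filtered by line bundles $\cO_{W^\circ}(-i)$ with $i\ge0$.

We construct compatible $\CC$-algebra sections
$\sigma_j\colon\cO_{X^\circ}\to\cR/t\fa^j$ of the reduction modulo $t$,
starting with $\sigma_0=\mathrm{id}$. Pulling back
$\cR/t\fa^{j+1}\to\cR/t\fa^j$ along $\sigma_j$ gives a square-zero
extension $\mathcal B$ of $\cO_{X^\circ}$ by $\cN_j$. Its conormal sequence
restricts to
$$
0\longrightarrow\cN_j\longrightarrow\Omega_{\mathcal
B}|_{W^\circ}\longrightarrow\Omega_X|_{W^\circ}\longrightarrow0 .
$$
This is exact on the left because $\cN_j$ is torsion-free and $X$ is smooth
at the generic point of $W$. By Theorem~\ref{thm-van} it splits. A
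retraction is a derivation $\mathcal B\to\cN_j$ that is the identity on
$\cN_j$. Its kernel is a subalgebra mapping isomorphically onto
$\cO_{X^\circ}$, and this gives $\sigma_{j+1}$.

The limit of the $\sigma_j$ extends by continuity to a map from
$\cO_\fU[[t]]$ to the $\fa$-adic completion of $\cR|_U$. This map is the
identity modulo $t$, so by flatness it is an isomorphism.
\end{proof}

The next lemma follows Hartshorne's argument \cite{Har} for formal functions
along a subvariety with ample normal bundle. Here Lemma~\ref{lem-fin} takes
the place of completeness.

\begin{lemma}\label{lem-formal}
For every $m\ge1$ the space $H^0(\fU,\omega_\fU^m)$ is finite-dimensional.
\end{lemma}

\begin{proof}
Filter by the order of vanishing along $W\cap U$. The $i$th quotient embeds
in $H^0(W\cap U,\omega_U^m(-i))^{\oplus(i+1)}$. Pull back to $W'$ and extend
over codimension $2$. Then this space embeds in $H^0(W'\setminus
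Z',\lambda^{nm-ei})^{\oplus(i+1)}$, and Lemma~\ref{lem-fin} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Choose $m$ such that $mK_{\cY/S}$ is Cartier and defines a birational map on
the generic fibre. By Lemma~\ref{lem-triv}, restriction gives a homomorphism
of graded rings
$$
\bigoplus_{l\ge0}H^0(\cY,lmK_{\cY/S})\otimes_{\cO(S)}\CC[[t]]
\longrightarrow\bigoplus_{l\ge0}H^0(\fU,\omega_\fU^{lm})[[t]].
$$
It is injective modulo $t$, and hence injective.

Let $u_0,\dots,u_p$ be a basis of $H^0(\fU,\omega_\fU^m)$, which exists by
Lemma~\ref{lem-formal}. These sections generate a graded integral domain,
because $\fU$ is connected and regular. Let $V$ be the corresponding
projective variety over $\CC$. Every relative $m$-canonical form on $\cY$ is
a linear combination of the $u_i$ with coefficients in $\CC[[t]]$. We
therefore have a dominant rational map
$$
V\times_\CC\operatorname{Spec}\CC((t))\dashrightarrow
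\cY\times_S\operatorname{Spec}\CC((t)).
$$
Replacing $V$ by a general linear section, we may assume that $\dim V=n$.
The map is defined over a finitely generated $\cO(S)$-subalgebra of
$\CC((t))$, whose spectrum dominates $S$. So the fixed variety $V$ dominates
all but finitely many fibres of $\cY\to S$.

A fixed variety dominates only finitely many birational classes of varieties
of general type (\cite{Mae}, \cite{HM1}). Hence infinitely many fibres are
birational to one another. The relative canonical model of $\cY\to S$ exists
by \cite{BCHM}. Since the plurigenera are constant, its fibres are the
canonical models of the fibres of $\cY$. It defines a morphism from $S$ to
the separated coarse moduli space of stable varieties \cite{Kol}. This
morphism has an infinite fibre, so it is constant. Thus every fibre of $\cY$
has the same canonical model as $Y$, and is birational to $X$.
\end{proof}

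\begin{thebibliography}{BCHM}

\bibitem[BBBF]{BBBF} I.~Barros, P.~Beri, E.~Brakkee, L.~Flapan,
Kodaira dimension of moduli spaces of hyperk\"ahler varieties.
arXiv:2212.12586.

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan,
Existence of minimal models for varieties of log general type.
J. Amer. Math. Soc. 23 (2010).

\bibitem[Bo]{Bo} R.~Borcherds, The Gross--Kohnen--Zagier theorem in higher
dimensions. Duke Math. J. 97 (1999).

\bibitem[CV]{CV} E.~Calabi, E.~Vesentini, On compact, locally symmetric
K\"ahler manifolds. Ann. of Math. 71 (1960).

\bibitem[De]{De} P.~Deligne, Un th\'eor\`eme de finitude pour la monodromie.
In: Discrete groups in geometry and analysis, Progr. Math. 67 (1987).

\bibitem[Dem]{Dem} J.-P.~Demailly, Complex analytic and differential
geometry. Grenoble, 2012.

\bibitem[GHS1]{GHS1} V.~Gritsenko, K.~Hulek, G.K.~Sankaran, The Kodaira
dimension of the moduli of K3 surfaces. Invent. Math. 169 (2007).

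\bibitem[GHS2]{GHS2} V.~Gritsenko, K.~Hulek, G.K.~Sankaran, Moduli spaces of
irreducible symplectic manifolds. Compos. Math. 146 (2010).

\bibitem[GHS3]{GHS3} V.~Gritsenko, K.~Hulek, G.K.~Sankaran, Moduli spaces of
polarised symplectic O'Grady varieties and Borcherds products.
J. Differential Geom. 88 (2011).

\bibitem[GHS4]{GHS4} V.~Gritsenko, K.~Hulek, G.K.~Sankaran, Abelianisation of
orthogonal groups and the fundamental group of modular varieties.
J. Algebra 322 (2009).

\bibitem[Ha]{Ha} P.~Hacking, The moduli space of curves is rigid.
Algebra Number Theory 2 (2008).

\bibitem[Har]{Har} R.~Hartshorne, Cohomological dimension of algebraic
varieties. Ann. of Math. 88 (1968).

\bibitem[HM1]{HM1} C.~Hacon, J.~McKernan, Boundedness of pluricanonical maps
of varieties of general type. Invent. Math. 166 (2006).

\bibitem[HM2]{HM2} C.~Hacon, J.~McKernan, On Shokurov's rational
connectedness conjecture. Duke Math. J. 138 (2007).

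\bibitem[HPT]{HPT} B.~Hassett, A.~Pirutka, Y.~Tschinkel, Stable rationality
of quadric surface bundles over surfaces. Acta Math. 220 (2018).

\bibitem[HT]{HT} J.-M.~Hwang, W.-K.~To, Uniform boundedness of level
structures on abelian varieties over complex function fields.
Math. Ann. 335 (2006).

\bibitem[Ka]{Ka} Y.~Kawamata, Deformations of canonical singularities.
J. Amer. Math. Soc. 12 (1999).

\bibitem[Kol]{Kol} J.~Koll\'ar, Families of varieties of general type.
Cambridge University Press, 2023.

\bibitem[Kon]{Kon} S.~Kond\=o, The rationality of the moduli space of
Enriques surfaces. Compositio Math. 91 (1994).

\bibitem[Ku]{Ku} S.~Kudla, Central derivatives of Eisenstein series and
height pairings. Ann. of Math. 146 (1997).

\bibitem[KM]{KM} S.~Kudla, J.~Millson, The theta correspondence and harmonic
forms I. Math. Ann. 274 (1986).

\bibitem[La]{La} R.~Lazarsfeld, Positivity in algebraic geometry II.
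Springer, 2004.

\bibitem[Ma]{Ma} S.~Ma, On the Kodaira dimension of orthogonal modular
varieties. Invent. Math. 212 (2018).

\bibitem[Mae]{Mae} K.~Maehara, A finiteness property of varieties of general
type. Math. Ann. 262 (1983).

\bibitem[Mar]{Mar} E.~Markman, A survey of Torelli and monodromy results for
holomorphic-symplectic varieties. In: Complex and differential geometry,
Springer Proc. Math. 8 (2011).

\bibitem[Mu]{Mu} D.~Mumford, Hirzebruch's proportionality theorem in the
non-compact case. Invent. Math. 42 (1977).

\bibitem[Na]{Na} A.~Nadel, The nonexistence of certain level structures on
abelian varieties over complex function fields. Ann. of Math. 129 (1989).

\bibitem[Ta]{Ta} S.~Takayama, On the invariance and lower semi-continuity of
plurigenera of algebraic varieties. J. Algebraic Geom. 16 (2007).

\bibitem[Ve]{Ve} M.~Verbitsky, Mapping class group and a global Torelli
theorem for hyperk\"ahler manifolds. Duke Math. J. 162 (2013);
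errata, 169 (2020).

\end{thebibliography}

\end{document}
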